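\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=23mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\eps{\varepsilon}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\bE{\mathbb{E}}
\def\bR{\mathbb{R}}
\def\Pb{\mathbb{P}}
\def\bx{\boldsymbol{x}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}

\title{Gaussian colorings and cliques with few colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $r\geq 3$, we construct $r$-edge-colorings of complete graphs in which every $k$-clique contains all $r$ colors, on exponentially more vertices than the uniformly random coloring provides. This improves the lower bound in a problem of Erd\H{o}s, Hajnal and Rado from 1965. The construction is based on Gaussian random graphs, and it beats the random coloring for every set-coloring Ramsey number with at least three colors.
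\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Given integers $r>s\geq 1$ and $k\geq 3$, let $Q_{r,s}(k)$ be the least $n$ for which every coloring of the edges of $K_n$ with $r$ colors has a $k$-clique using at most $s$ colors. A close relative is the \textit{set-coloring Ramsey number} $R_{r,s}(k)$. This is the least $n$ such that, whenever each edge of $K_n$ is given a set of $s$ out of $r$ colors, some $k$-clique has a color common to all of its edges. For $s=1$ both are the usual multicolor Ramsey number. They also agree for $s=r-1$, as one sees by labeling each edge with the color it lacks. In that case the question is how large an $r$-colored complete graph can be if every $k$ vertices span all $r$ colors. This question goes back to a 1965 paper of Erd\H{o}s, Hajnal and Rado \cite{EHR}, and the numbers $Q_{r,s}(k)$ for general $s$ were studied by Chung and Liu \cite{CL}.

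Erd\H{o}s, Hajnal and Rado conjectured that $R_{r,r-1}(k)\leq 2^{\delta(r)k}$ for some $\delta(r)$ tending to zero. Erd\H{o}s and Szemer\'edi \cite{ES} confirmed this in 1972 by showing that
\[2^{\Omega(k/r)}\leq R_{r,r-1}(k)\leq 2^{O(k\log r/r)}.\]
Upper bounds for general $s$ were obtained by Conlon, Fox, He, Mubayi, Suk and Verstra\"ete \cite{CFHMSV} for $R_{r,s}(k)$, and by Chen, Fan and Wang \cite{CFW} for $Q_{r,s}(k)$.

The lower bound above comes from coloring the edges independently at random. Much better constructions are known when $r-s$ is large. For set-colorings there are products built from error-correcting codes \cite{CFHMSV}, and the random blow-ups of Arag\~ao, Collares, Marciano, Martins and Morris \cite{ACMMM}, which work for $s\leq r-C\log r$. For $s=1$ and $r\geq 3$ there are algebraic constructions, such as those of Conlon and Ferber \cite{CF} and Brada\v{c} \cite{Bra}. None of these applies to the original case $s=r-1$. There, as far as we know, the random coloring has never been improved by an exponential factor for any $r$. It is still the source of the lower bounds on $Q_{r,s}(k)$ in the recent paper \cite{CFW}.

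In this paper we show that the random coloring is not optimal for any $r\geq 3$. Our starting point is the discovery of Ma, Shen and Xie \cite{MSX} that random geometric graphs beat the binomial random graph for the off-diagonal Ramsey numbers $R(\ell,C\ell)$. We use the Gaussian version of their model, due to Hunter, Milojevi\'c and Sudakov \cite{HMS}. (See \cite{LN} for a refinement, and \cite{ALM,CP} for applications to the case $s=1$.) A geometric graph suppresses cliques in one color and encourages them in the other, and these works profit from the two colors playing different roles. In our problem all colors play the same role. We use one Gaussian graph for each color and let the graphs compete for every edge. With three or more colors, the gain can then be concentrated in one graph while the loss is divided among the others, and this leaves a net gain for all colors at once.

The benchmark is easy to compute. Suppose that every edge receives a uniformly random set of $s$ colors. A given color is common to all edges of a given $k$-clique with probability $(s/r)^{\binom k2}$, so a good coloring exists whenever $r\binom nk(s/r)^{\binom k2}<1$. This gives $R_{r,s}(k)\geq (\sqrt{r/s}+o(1))^k$, see \cite{XSSL}, and the same bound follows for $Q_{r,s}(k)$ by using one random color per edge. Our main result increases the base of the exponential.

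\begin{theorem}\label{thm:main}
For all integers $r>s\geq 1$ with $r\geq 3$, there is $\eps=\eps(r,s)>0$ such that
\[R_{r,s}(k)\geq \big(\sqrt{r/s}+\eps\big)^k\]
once $k$ is large enough. If $r\neq 2s$, the same bound holds for $Q_{r,s}(k)$.
\end{theorem}

The cases left out are $R_{2,1}(k)$, which is the diagonal Ramsey number $R(k,k)$, and $Q_{2s,s}(k)$, which is at most $R(k,k)$ because the colors can be merged into two groups. Thus an exponential improvement in any remaining case would also improve Erd\H{o}s' bound \cite{Erd} on $R(k,k)$.

The proof gives explicit bounds. The following ones, derived in Appendix~\ref{sec:explicit}, should be compared with the values $\sqrt{3/2}=1.2247\ldots$, $\sqrt 2=1.4142\ldots$ and $\frac1{2r}+O(r^{-2})$ given by the random coloring. Logarithms are natural throughout.

\begin{theorem}\label{thm:explicit}
For large $k$ we have $R_{3,2}(k)\geq 1.23^k$ and $R_{4,2}(k)\geq 1.43^k$. Moreover, as $r\to\infty$,
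\[\liminf_{k\to\infty}\frac{\log R_{r,r-1}(k)}{k}\geq \frac1{2r}+(1-o(1))\frac{\log r}{2r^2}.\]
\end{theorem}

\subsection{The Gaussian colorings}\label{sec:model}

All of our colorings are read off from the same random data.

\begin{definition}
To each vertex $i\in[n]$ assign vectors $\bx_i^1,\dots,\bx_i^r\sim\cN(0,I_d)$, all $rn$ of them independent. The \textit{score} of the color $a\in[r]$ on the edge $ij$ is $\langle \bx_i^a,\bx_j^a\rangle$, and the $r$ scores form the \textit{score vector} of $ij$.
\end{definition}

Almost surely there are no ties. We use one of the following three rules.
\begin{itemize}
\item[(a)] For $R_{r,s}(k)$, each edge receives the $s$ colors with the lowest scores.
\item[(b)] For $Q_{r,s}(k)$ with $s>r/2$, each edge receives the color with the highest score.
\item[(c)] For $Q_{r,s}(k)$ with $s<r/2$, each edge receives the color with the lowest score.
\end{itemize}
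Up to a permutation of the colors, a forbidden clique is one in which all score vectors lie in a certain set $A\subseteq\bR^r$. For rule (a), $A$ consists of the vectors whose first coordinate is among the $s$ smallest. For rules (b) and (c), it consists of the vectors whose largest, respectively smallest, coordinate has its index in $[s]$. We need only a few features of these sets. Below, $g$ always denotes a standard Gaussian vector in $\bR^r$, and $\one$ is the all-ones vector.

\begin{definition}
A \textit{region of type $(p,u,h,\theta)$} is a Borel set $A\subseteq\bR^r$, invariant under positive scaling and under adding multiples of $\one$, with the following properties. First, $\Pb[g\in A]=p\in(0,1)$. Second, the \textit{barycenter} $\nu=\bE[g\mid g\in A]$ has $u$ coordinates equal to $-h<0$ and $r-u$ coordinates equal to $\theta>0$.
\end{definition}

For such a set, $\langle g,\one\rangle$ is independent of the event $g\in A$. Hence $\langle\nu,\one\rangle=0$, that is,
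\begin{equation}\label{eq:balance}
uh=(r-u)\theta.
\end{equation}

Let us check that our three sets are regions. Write $g_{(1)}\leq\dots\leq g_{(r)}$ for the sorted coordinates of $g$, and let $m_r=\bE g_{(r)}>0$. The permutation which sorts $g$ is uniform and independent of the sorted values, so $p=s/r$ in each case. For rule (a) we get $\nu_1=\frac1s\sum_{j\leq s}\bE g_{(j)}<0$. For rules (b) and (c), the coordinates of $\nu$ outside $[s]$ equal $-m_r/(r-1)$ and $m_r/(r-1)$, respectively. The remaining coordinates are equal by symmetry, and have the opposite sign since $\langle\nu,\one\rangle=0$. Thus $u=1$, $u=r-s$ and $u=s$ in the three cases. Under the assumptions of Theorem~\ref{thm:main} we therefore always have $u<r/2$, and so $\theta<h$.

\subsection{From clique probabilities to lower bounds}

Let $P_{A,k}$ be the probability that all score vectors among $k$ given vertices lie in $A$. We fix a rational number $D>0$, let $k$ tend to infinity through the integers for which $Dk$ is an integer, and work in dimension
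\[d=D^2k^2+k+1.\]
The effect of the geometry is described by the function
\[\varphi(y)=D^2\log\Big(1+\frac yD\Big)-Dy+\frac{y^2}{2}=\int_0^y\frac{t^2}{D+t}\,dt\qquad(y>-D).\]

\begin{proposition}\label{prop:clique}
Let $A$ be a region of type $(p,u,h,\theta)$ and let $D>\theta$. Put $K=\frac{1-p}{p}$, $\beta=\frac{h^2}{D+h}$, $\gamma=\frac{\theta^2}{D-\theta}$ and
\begin{equation}\label{eq:rho}
\rho=\log\frac1p+u\varphi(h)+(r-u)\varphi(-\theta)-\frac{uK}{2}(\beta-\gamma)^2.
\end{equation}
Suppose that
\begin{equation}\label{eq:conditions}
D\geq Kh\qquad\text{and}\qquad x+\varphi(-x)\geq\max\{\rho,\ \theta+K/2\}\ \text{ for some }x\in(0,D).
\end{equation}
Then $P_{A,k}\leq\exp\big(-(\rho-o(1))k^2/2\big)$.
\end{proposition}

Here and in the proof, asymptotic notation refers to $k\to\infty$ with all other parameters fixed. The first term of (\ref{eq:rho}) is what independent edges would give. The next two can be predicted from the triangle heuristic of \cite{HMS}. If the condition on an edge gives its normalized score the mean $\nu_a$ in the $a$-th graph, then each triangle should change the clique probability by a factor of about $1+\sum_a\nu_a^3/\sqrt d$. The numbers $\nu_a$ sum to zero, and with two colors so do their cubes. With more colors the cubes need not cancel. For instance, when $r=3$ and $s=2$ the barycenter is a positive multiple of $(-2,1,1)$, and the sum of the cubes is negative.

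\begin{lemma}\label{lemma:union}
Let $A$ be the region of one of the rules (a), (b), (c), and suppose that Proposition~\ref{prop:clique} applies to it with $\rho>0$. Then the corresponding number $R_{r,s}(k)$ or $Q_{r,s}(k)$ is at least $e^{(\rho/2-o(1))k}$, as $k\to\infty$ through all integers.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemma:union} assuming Proposition~\ref{prop:clique}]
Fix $\eta\in(0,\rho/2)$, suppose that $Dk$ is an integer, and let $n=\lfloor e^{(\rho/2-\eta)k}\rfloor$. There are at most $2^r$ choices for the color or set of colors of a forbidden clique. So the expected number of forbidden cliques is at most $2^rn^kP_{A,k}\leq e^{-(\eta-o(1))k^2}$, which is less than $1$ for large $k$. The remaining values of $k$ are covered by monotonicity, since the admissible ones have bounded gaps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Proposition~\ref{prop:clique}]
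Let $A$ be the relevant region, so that $p=s/r$ and $\theta<h$. For fixed $y$ and $D\to\infty$ we have $\varphi(y)=\frac{y^3}{3D}+O(D^{-2})$, and also $\beta,\gamma=O(D^{-1})$. Using (\ref{eq:balance}), we get
\[\rho=\log\frac rs+\frac{uh^3-(r-u)\theta^3}{3D}+O(D^{-2})=\log\frac rs+\frac{uh(h^2-\theta^2)}{3D}+O(D^{-2}).\]
Hence $\rho>\log(r/s)$ if $D$ is a large integer. The conditions (\ref{eq:conditions}) also hold for large $D$, with $x=\log(r/s)+\theta+K$, because $\varphi(-x)\to0$ and $\rho\to\log(r/s)$. Lemma~\ref{lemma:union} now gives the theorem for any $\eps<e^{\rho/2}-\sqrt{r/s}$.
\end{proof}

\noindent\textit{Organization.} Section~\ref{sec:prelims} lists some facts about Gaussian measures and the function $\varphi$, whose proofs are in Appendix~\ref{sec:proofs}. In Section~\ref{sec:independent} we replace the scores by independent Gaussians, at the price of a weight that depends on eigenvalues. In Section~\ref{sec:linear} we make the logarithm of this weight linear and prove Proposition~\ref{prop:clique}. Appendix~\ref{sec:explicit} contains the choices of parameters for Theorem~\ref{thm:explicit}.

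\section{Preliminaries}\label{sec:prelims}

For symmetric $k\times k$ matrices we write $\langle B,Z\rangle=\sum_{i,j}B_{ij}Z_{ij}$ and $\|B\|_F^2=\langle B,B\rangle$. The all-ones matrix is $J$, and $\overline B=\langle J,B\rangle/k^2$ is the average entry of $B$.

A \textit{GOE matrix} is a random symmetric matrix $G$ with density proportional to $e^{-\|G\|_F^2/4}$. Its entries on and above the diagonal are independent centered Gaussians, with variance $2$ on the diagonal and $1$ off it. Completing the square shows that, for every symmetric $B$ and every nonnegative Borel function $f$,
\begin{equation}\label{eq:tilt}
\bE\big[f(G)e^{\langle B,G\rangle/2}\big]=e^{\|B\|_F^2/4}\,\bE[f(G+B)].
\end{equation}
We use two standard results. There is an absolute constant $C_0$ such that $G$ has operator norm at most $C_0\sqrt k$ with probability at least $1/2$ \cite[Corollary 4.4.8]{Ver}. Also, the unit sphere of $\bR^m$ has a $\frac12$-net of size at most $5^m$ \cite[Corollary 4.2.13]{Ver}.

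The first lemma controls the measure of a translated region. It requires no convexity, which matters because our regions are in general not convex.

\begin{lemma}\label{lemma:shift}
Let $A$ be a region of measure $p$ with barycenter $\nu$, and let $K=(1-p)/p$. For all $b\in\bR^r$ and $c\in\bR$,
\[\log\Pb[g+b\in A]\leq\log p+\sum_{a=1}^r\Big(\nu_ab_a+\frac K2(b_a-c)^2\Big).\]
\end{lemma}

From now on we set $\varphi(y)=-\infty$ for $y\leq-D$. Note that $\varphi(y)$ has the same sign as $y$. For $N\geq 0$ define
\begin{equation}\label{eq:Gamma}
\Gamma(N)=\sup_{x\geq0}\big(Nx+\varphi(-x)\big).
\end{equation}

\begin{lemma}\label{lemma:functions}
The functions $\varphi$ and $\Gamma$ have the following properties.
\begin{itemize}
\item[(i)] We have $|\varphi(y)|\leq|y|^3/D$ for $y\geq-D/2$, and $\varphi(y)/y^2$ is increasing for $y>0$.
\item[(ii)] We have $\Gamma(0)=0$, and $\Gamma'$ is the inverse of the map $x\mapsto x^2/(D-x)$ on $[0,D)$. In particular, $\Gamma'$ is increasing and concave with values in $[0,D)$. The supremum in (\ref{eq:Gamma}) is attained at $x=\Gamma'(N)$.
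\item[(iii)] If $y\geq 0$ and $N=y^2/(D+y)$, then $\varphi(y)=Ny-N^2/2-\Gamma(N)$.
\end{itemize}
\end{lemma}

At the very end of the proof we will need the following inequalities in one variable.

\begin{lemma}\label{lemma:one_variable}
Let $K>0$, $0<\theta<D$ and $\gamma=\theta^2/(D-\theta)$, and suppose that $\Gamma(1)\geq\theta+K/2$. Then $K\gamma\leq\theta$, and for every $N\in[0,1]$,
\[\frac K2N^2\leq\Gamma(N)\qquad\text{and}\qquad\theta N+\frac K2(N-\gamma)^2-\Gamma(N)\leq-\varphi(-\theta).\]
\end{lemma}

\section{Independent scores}\label{sec:independent}

In this section we look at a single color. Let $\bx_1,\dots,\bx_k\sim\cN(0,I_d)$ be independent, let $W=(\langle\bx_i,\bx_j\rangle)_{i,j}$ be their Gram matrix, and put
\[Z=\frac{W-D^2k^2I}{Dk}.\]
Off the diagonal, the entries of $Z$ are the scores divided by $Dk$. For a symmetric matrix $Y$, let $\lambda_1,\dots,\lambda_k$ be the eigenvalues of $Y/k$ and define
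\[\Psi(Y)=\sum_{i=1}^k\varphi(\lambda_i).\]

We start from the triangular coordinates used in \cite[Section 4]{HMS}, which give the classical Wishart density of $W$. Comparing this density with the GOE is a known technique when $d$ has order at least $k^3$, see \cite{BDER,RR}. In our dimension the two laws are far apart, and $\Psi$ measures the difference.

\begin{lemma}\label{lemma:density}
With respect to the law of a GOE matrix, $Z$ has density $c_k\exp\big(\frac{k^2}2\Psi\big)$, where $c_k\leq e^{o(k^2)}$.
\end{lemma}

\begin{proof}
The Gram--Schmidt process gives the Bartlett decomposition $W=LL^\top$. Here $L$ is lower triangular with independent entries, $L_{ij}\sim\cN(0,1)$ for $j<i$, and $L_{ii}>0$ satisfies $L_{ii}^2\sim\chi^2_{d-i+1}$. So the density of $L$ is proportional to $e^{-\tr(LL^\top)/2}\prod_iL_{ii}^{d-i}$. If the entries are listed row by row, the map $L\mapsto LL^\top$ has a triangular Jacobian matrix, with determinant $2^k\prod_iL_{ii}^{k-i+1}$. Therefore, on positive definite matrices, the density of $W$ is proportional to
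\[(\det W)^{(d-k-1)/2}e^{-\tr W/2}.\]
We have $d-k-1=D^2k^2$, and the eigenvalues of $W$ are $D^2k^2(1+\lambda_i/D)$, where $\lambda_i$ are the eigenvalues of $Z/k$. Hence the density of $Z$ vanishes unless all $\lambda_i>-D$, and there it is proportional to
\[\exp\bigg(\frac{k^2}2\sum_i\Big(D^2\log\Big(1+\frac{\lambda_i}D\Big)-D\lambda_i\Big)\bigg).\]
The GOE density is proportional to $\exp\big(-\frac{k^2}{4}\sum_i\lambda_i^2\big)$, so the ratio has the stated form.

To bound $c_k$, note that with probability at least $1/2$ all eigenvalues of $G/k$ are at most $C_0k^{-1/2}$ in absolute value. On this event $|\Psi(G)|=O(k^{-1/2})$ by Lemma~\ref{lemma:functions}(i). Thus $1=c_k\bE e^{k^2\Psi(G)/2}\geq\frac12c_ke^{-O(k^{3/2})}$.
\end{proof}

The next lemma allows us to discard matrices with unusually large entries.

\begin{lemma}\label{lemma:bounded}
For every $C>0$ there is $M\geq 1$ such that $\Pb[\|Z\|_F>Mk]\leq e^{-Ck^2}$ for large $k$.
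\end{lemma}

\begin{proof}
Since the coordinates of the vectors $\bx_i$ are independent, $W=\sum_{t=1}^dw_tw_t^\top$ for independent $w_t\sim\cN(0,I_k)$. Let $B$ be symmetric with $\|B\|_F=1$ and eigenvalues $b_1,\dots,b_k$. As $-\log(1-x)\leq x+x^2$ for $|x|\leq1/2$, we have
\[\bE e^{\langle B,W-dI\rangle/4}=\prod_{i=1}^k\Big((1-b_i/2)^{-1/2}e^{-b_i/4}\Big)^d\leq\prod_{i=1}^k e^{db_i^2/8}=e^{d/8}.\]
We apply Markov's inequality to each $B$ in a $\frac12$-net of the unit sphere of symmetric matrices. This gives $\Pb[\|W-dI\|_F\geq2y]\leq5^{k^2}e^{d/8-y/4}$ for every $y>0$. For $y=MDk^2/4$ and large $M$, the right-hand side is at most $e^{-Ck^2}$. Outside this event, $\|Z\|_F\leq\big(2y+(k+1)\sqrt k\big)/(Dk)\leq Mk$.
\end{proof}

\section{Linearizing the weight}\label{sec:linear}

If $\Psi$ were linear, then by (\ref{eq:tilt}) the weight in Lemma~\ref{lemma:density} would only shift the scores, and different edges would remain independent. We will show that $\Psi$ is bounded above by the maximum of $e^{o(k^2)}$ affine functions, which is few enough for a union bound. This strategy comes from the theory of nonlinear large deviations \cite{CD}, where nets of low-rank matrices were used in a similar way by Cook and Dembo \cite{CoD}.

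Write $\Psi=\Psi_++\Psi_-$, where the two terms collect the positive and the negative eigenvalues. The negative part is responsible for the gain, and a single affine function is enough to capture it.

\begin{lemma}\label{lemma:negative}
For every symmetric $Y$ and every $\beta\geq0$, we have $\Psi_-(Y)\leq\beta\overline Y+\Gamma(\beta)$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the least eigenvalue of $Y/k$. Testing against the all-ones vector gives $\lambda\leq\overline Y$. If $\lambda\geq0$, then $\Psi_-(Y)=0$ and the right-hand side is nonnegative. Otherwise, (\ref{eq:Gamma}) gives $\Psi_-(Y)\leq\varphi(\lambda)\leq\beta\lambda+\Gamma(\beta)\leq\beta\overline Y+\Gamma(\beta)$.
\end{proof}

For the positive part, the point is that only a few large eigenvalues matter.

\begin{lemma}\label{lemma:positive}
For every $M\geq 1$ there are a number $\delta_k=o(1)$ and a family $\cT$ of $e^{o(k^2)}$ positive semidefinite matrices with the following property. For every symmetric $Y$ with $\|Y\|_F\leq Mk$, some $\Theta\in\cT$ satisfies
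\begin{equation}\label{eq:positive}
\Psi_+(Y)\leq\frac{\langle\Theta,Y\rangle}{k^2}-\frac{N^2}2-\Gamma(N)+\delta_k,\qquad\text{where }N=\frac{\|\Theta\|_F}k.
\end{equation}
\end{lemma}

\begin{proof}
Let $q=\lfloor M^2\sqrt k\rfloor$. Let $\cT$ consist of all products $VV^\top$, where $V$ is a $k\times q$ matrix whose entries are multiples of $k^{-3}$ in $[-k,k]$. Then $|\cT|\leq(2k^4+1)^{kq}=e^{o(k^2)}$.

Given $Y$, call an eigenvalue $\lambda_i$ of $Y/k$ \textit{large} if $\lambda_i>k^{-1/4}$. Since $\sum_i\lambda_i^2\leq M^2$, at most $q$ eigenvalues are large. By Lemma~\ref{lemma:functions}(i), the other positive eigenvalues contribute at most $M^2k^{-1/4}/D$ to $\Psi_+(Y)$. Let $Y'$ be the part of the spectral decomposition of $Y$ belonging to the large eigenvalues, and let $y=\|Y'\|_F/k\leq M$. The squares of the large eigenvalues sum to $y^2$, and $\varphi(t)/t^2$ is increasing, so these eigenvalues contribute at most $\varphi(y)$.

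Now put $\Theta_0=\frac y{D+y}Y'$ and $N_0=\frac{y^2}{D+y}\leq M$. Then $\|\Theta_0\|_F=kN_0$ and $\langle\Theta_0,Y\rangle=k^2N_0y$. By Lemma~\ref{lemma:functions}(iii),
\[\Psi_+(Y)\leq\varphi(y)+O(k^{-1/4})=\frac{\langle\Theta_0,Y\rangle}{k^2}-\frac{N_0^2}2-\Gamma(N_0)+O(k^{-1/4}).\]

It remains to round $\Theta_0$. It is positive semidefinite of rank at most $q$, so $\Theta_0=V_0V_0^\top$ for a $k\times q$ matrix $V_0$ of operator norm at most $\sqrt{Mk}$. Round the entries of $V_0$ to multiples of $k^{-3}$, obtaining $V$. For large $k$ we have $\|V-V_0\|_F\leq k^{-2}$, so $\Theta=VV^\top$ lies in $\cT$ and $\|\Theta-\Theta_0\|_F\leq2\sqrt{Mk}\,k^{-2}+k^{-4}\leq1$. Since $\Gamma$ is $D$-Lipschitz, replacing $\Theta_0$ by $\Theta$ changes the last display by $O(1/k)$. None of the error terms depends on $Y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clique}]
Let $Z^1,\dots,Z^r$ be the independent copies of $Z$ coming from the $r$ colors, and let $G^1,\dots,G^r$ be independent GOE matrices. Take $M$ from Lemma~\ref{lemma:bounded} with $C=|\rho|+1$, and take $\cT$ from Lemma~\ref{lemma:positive}.

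Fix $\Theta^1,\dots,\Theta^r\in\cT$. Let $\cS$ be the set of tuples $(Y^1,\dots,Y^r)$ of symmetric matrices such that $(Y^a_{ij})_{a\in[r]}\in A$ for all $i<j$, and each pair $Y^a,\Theta^a$ satisfies (\ref{eq:positive}). Write $P=\Pb[(Z^1,\dots,Z^r)\in\cS]$. Suppose that all score vectors lie in $A$ and that $\|Z^a\|_F\leq Mk$ for every $a$. Since $A$ is invariant under scaling, $(Z^1,\dots,Z^r)$ then belongs to one of the $|\cT|^r=e^{o(k^2)}$ sets $\cS$. By Lemma~\ref{lemma:bounded} and a union bound, it is therefore enough to show that
\begin{equation}\label{eq:goal}
\frac2{k^2}\log P\leq-\rho+o(1),
\end{equation}
uniformly in the choice of $\Theta^1,\dots,\Theta^r$. By Lemma~\ref{lemma:density},
\begin{equation}\label{eq:weighted}
P\leq e^{o(k^2)}\,\bE\bigg[\one_{\cS}(G^1,\dots,G^r)\exp\Big(\frac{k^2}2\sum_{a=1}^r\Psi(G^a)\Big)\bigg].
\end{equation}
Let $N_a=\|\Theta^a\|_F/k$ and $t_a=\overline{\Theta^a}$. Positive semidefiniteness and the Cauchy--Schwarz inequality give $0\leq t_a\leq N_a$. Note also that (\ref{eq:conditions}) implies $\Gamma(1)\geq\max\{\rho,\theta+K/2\}$.

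\medskip
\noindent\textit{Case 1: $N_a>1$ for some $a$.} In (\ref{eq:weighted}) we use $\Psi\leq\Psi_+$ and (\ref{eq:positive}), and then drop the indicator. By (\ref{eq:tilt}) we have $\bE e^{\langle\Theta^a,G^a\rangle/2}=e^{k^2N_a^2/4}$, and so
\[\frac2{k^2}\log P\leq-\sum_{a=1}^r\Gamma(N_a)+o(1)\leq-\Gamma(1)+o(1)\leq-\rho+o(1).\]

\medskip
\noindent\textit{Case 2: $N_a\leq1$ for all $a$.} Let $U$ be the set of the $u$ colors with $\nu_a=-h$. Define $B^a=\Theta^a+\beta J$ for $a\in U$, and $B^a=\Theta^a$ for $a\notin U$. We bound $\Psi_+$ by (\ref{eq:positive}). We bound $\Psi_-$ by Lemma~\ref{lemma:negative} when $a\in U$, and by zero otherwise. On $\cS$ this gives
\[\sum_{a=1}^r\Psi(G^a)\leq\sum_{a=1}^r\bigg(\frac{\langle B^a,G^a\rangle}{k^2}-\frac{N_a^2}2-\Gamma(N_a)\bigg)+u\Gamma(\beta)+o(1).\]
Substitute this into (\ref{eq:weighted}), keep from the indicator only the conditions involving $A$, and apply (\ref{eq:tilt}) to each color. After the shift, the vectors $(G^a_{ij}+B^a_{ij})_{a\in[r]}$ for $i<j$ are independent, and they are distributed as $g+b_{ij}$ with $b_{ij}=(B^a_{ij})_{a\in[r]}$. For $a\in U$ we have $\|B^a\|_F^2/k^2=N_a^2+2\beta t_a+\beta^2$, and Lemma~\ref{lemma:functions}(iii) gives $\Gamma(\beta)+\beta^2/2=\beta h-\varphi(h)$. Consequently,
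\begin{equation}\label{eq:shifted}
\frac2{k^2}\log P\leq\sum_{a\in U}\big(\beta t_a+\beta h-\varphi(h)\big)-\sum_{a=1}^r\Gamma(N_a)+\frac2{k^2}\sum_{i<j}\log\Pb[g+b_{ij}\in A]+o(1).
\end{equation}

Next, we apply Lemma~\ref{lemma:shift} with $c=\gamma$ to every pair $i<j$, and extend the resulting sums to include the diagonal. This can only increase the quadratic terms. It changes the linear terms by $o(1)$, because $|\tr B^a|\leq\sqrt k\|B^a\|_F=O(k^{3/2})$. We obtain
\begin{equation}\label{eq:edges}
\frac2{k^2}\sum_{i<j}\log\Pb[g+b_{ij}\in A]\leq\log p+\sum_{a=1}^r\bigg(\nu_a\overline{B^a}+\frac{K\|B^a-\gamma J\|_F^2}{2k^2}\bigg)+o(1).
\end{equation}
Together, (\ref{eq:shifted}) and (\ref{eq:edges}) bound $\frac2{k^2}\log P$ by $\log p+\sum_aT_a+o(1)$, where $T_a$ collects the terms belonging to the color $a$.

For $a\in U$ we have $\nu_a\overline{B^a}=-h(t_a+\beta)$, and hence
\[T_a=-\varphi(h)+\frac K2(\beta-\gamma)^2+t_a\big(\beta-h+K(\beta-\gamma)\big)+\Big(\frac K2N_a^2-\Gamma(N_a)\Big).\]
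The assumption $D\geq Kh$ is equivalent to $K\beta\leq h-\beta$. Since $t_a\geq0$ and $\gamma\geq 0$, the third term is not positive. Neither is the fourth, by Lemma~\ref{lemma:one_variable}. Thus $T_a\leq-\varphi(h)+\frac K2(\beta-\gamma)^2$.

For $a\notin U$ we use $t_a\leq N_a$, the inequality $K\gamma\leq\theta$ and the last bound of Lemma~\ref{lemma:one_variable} to get
\[T_a=(\theta-K\gamma)t_a+\frac K2(N_a^2+\gamma^2)-\Gamma(N_a)\leq\theta N_a+\frac K2(N_a-\gamma)^2-\Gamma(N_a)\leq-\varphi(-\theta).\]
Summing over the colors gives $\log p+\sum_aT_a\leq-\rho$. This proves (\ref{eq:goal}), and with it the proposition.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

We have shown that the random coloring is exponentially far from optimal for all of the numbers $R_{r,s}(k)$ and $Q_{r,s}(k)$, except possibly for $R_{2,1}(k)$ and $Q_{2s,s}(k)$. In these exceptional cases the natural regions have $u=r/2$ and $h=\theta$. Since $\varphi(h)+\varphi(-h)=D^2\log(1-h^2/D^2)+h^2<0$, Proposition~\ref{prop:clique} then gives less than the random coloring, whatever the value of $D$. In particular, we obtain nothing new about $R(k,k)$.

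Our results also do not change the order of magnitude, as a function of $r$, of the exponent in the lower bound of Erd\H{o}s and Szemer\'edi. Theorem~\ref{thm:explicit} improves its second-order term by a factor of order $\log r$, but leaves the leading term $\frac1{2r}$ as it was. This is all that Proposition~\ref{prop:clique} can give for our coloring, because $\varphi(h)\leq h^2/2=(1+o(1))r^{-2}\log r$. It would be interesting to know whether there is an absolute constant $c>0$ such that $R_{r,r-1}(k)\geq e^{(1/2+c)k/r}$ for every $r$ and all large $k$.

\appendix

\section{Proofs of the preliminary lemmas}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lemma:shift}]
Replacing $b$ by $b-c\one$ changes neither $\Pb[g+b\in A]$ nor $\langle\nu,b\rangle$, so we may assume that $c=0$. We estimate the complementary event. Using $e^x\geq1+x$ and $\bE[g\one_{g\notin A}]=-p\nu$, we have
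\[\Pb[g+b\notin A]=\bE\big[\one_{g\notin A}\,e^{\langle b,g\rangle-\|b\|^2/2}\big]\geq1-p-p\langle\nu,b\rangle-\frac{1-p}2\|b\|^2.\]
Therefore $\Pb[g+b\in A]\leq p\big(1+\langle\nu,b\rangle+\frac K2\|b\|^2\big)$, and a second use of $1+x\leq e^x$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:functions}]
Part (i) follows from the formula $\varphi(y)=y^2\int_0^1\frac{t^2y}{D+ty}\,dt$. The integrand is increasing in $y$, and it is at most $2t^2|y|/D$ in absolute value when $y\geq-D/2$.

For (ii), the derivative of $Nx+\varphi(-x)$ with respect to $x$ is $N-\frac{x^2}{D-x}$. The map $x\mapsto\frac{x^2}{D-x}$ is an increasing convex bijection from $[0,D)$ to $[0,\infty)$, so its inverse $\xi$ is increasing and concave. The supremum is attained at $x=\xi(N)$. Comparing the maximizers for two values $N<N'$ gives $\xi(N)\leq\frac{\Gamma(N')-\Gamma(N)}{N'-N}\leq\xi(N')$. Hence $\Gamma'=\xi$, and clearly $\Gamma(0)=0$.

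For (iii), let $x=y-N=\frac{Dy}{D+y}$. Then $\frac{x^2}{D-x}=N$, so $\Gamma(N)=Nx+\varphi(-x)$. Moreover, $(1+y/D)(1-x/D)=1$ and $D(y-x)=xy$, which gives
\[\varphi(y)+\varphi(-x)=-xy+\frac{x^2+y^2}2=\frac{N^2}2.\]
It follows that $\Gamma(N)=N(y-N)+N^2/2-\varphi(y)$, as claimed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:one_variable}]
As $\Gamma'$ is concave and $\Gamma'(0)=0$, we have $\Gamma'(Nt)\geq N\Gamma'(t)$ for $N\in[0,1]$. So $\Gamma(N)=N\int_0^1\Gamma'(Nt)\,dt\geq N^2\Gamma(1)\geq\frac K2N^2$.

Let $\psi(N)=\theta N+\frac K2(N-\gamma)^2-\Gamma(N)$. Since $\Gamma'(\gamma)=\theta<\Gamma(1)\leq\Gamma'(1)$, we have $\gamma<1$. Hence $\psi(1)\leq\theta+K/2-\Gamma(1)\leq0$, whereas $\psi(\gamma)=-\varphi(-\theta)>0$ by Lemma~\ref{lemma:functions}(ii). The derivative $\psi'(N)=\theta+K(N-\gamma)-\Gamma'(N)$ is convex, vanishes at $\gamma$, and must be negative somewhere in $(\gamma,1)$. By convexity, $\psi'\geq0$ on $[0,\gamma]$. In particular, $\theta-K\gamma=\psi'(0)\geq0$. Convexity also shows that the points of $[\gamma,1]$ at which $\psi'\leq0$ form an interval containing $\gamma$. Thus the maximum of $\psi$ on $[0,1]$ is $\max\{\psi(\gamma),\psi(1)\}=-\varphi(-\theta)$.
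\end{proof}

\section{Explicit bounds}\label{sec:explicit}

Proposition~\ref{prop:clique} does not require $D$ to be large, and we now take advantage of this. We use rule (a), so that $u=1$, $p=s/r$, $K=(r-s)/s$ and $\theta=h/(r-1)$. We need the following classical facts about the expected maximum of $r$ independent standard Gaussians (see \cite{DN}):
\[m_3=\frac3{2\sqrt\pi},\qquad m_4=\frac{6\arctan\sqrt2}{\pi^{3/2}},\qquad m_r=(1+o(1))\sqrt{2\log r}\ \text{ as }r\to\infty.\]

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Recall that $h=-\frac1s\sum_{j\leq s}\bE g_{(j)}$. For $s=r-1$ this equals $m_r/(r-1)$. For $(r,s)=(4,2)$, symmetry gives $h=\frac12(\bE g_{(3)}+m_4)$. Deleting a random coordinate of $g$ shows that $m_3=\frac34m_4+\frac14\bE g_{(3)}$, so $h=2m_3-m_4$. The table records our choices of $D$ and $x$ in the two small cases, together with the resulting values rounded to five decimal places.
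\[
\begin{array}{c|c|c}
(r,s)&(3,2)&(4,2)\\ \hline
K,\ D,\ x&1/2,\ 1,\ 3/5&1,\ 2,\ 1\\
h&0.42314&0.66319\\
\theta&0.21157&0.22106\\
\beta-\gamma&0.06904&0.13768\\
\varphi(h)&0.01925&0.03904\\
\varphi(-\theta)&-0.00376&-0.00196\\ \hline
\rho&0.41600&0.71682\\
\theta+K/2&0.46157&0.72106\\
x+\varphi(-x)&0.46371&0.72741
\end{array}
\]
In both cases $D>\theta$ and (\ref{eq:conditions}) holds. Since $2\log1.23<0.4141$ and $2\log1.43<0.7154$, the first two bounds follow from Lemma~\ref{lemma:union}.

Now let $s=r-1$, and let the asymptotic notation refer to $r\to\infty$. Here $K=\frac1{r-1}$, $h=Km_r$ and $\theta=K^2m_r$. We choose $D=2K$. For large $r$ we have $Kh=\theta\leq D/2$, which gives the first condition in (\ref{eq:conditions}), as well as $\gamma\leq\theta\leq h$. The main term is
\[\varphi(h)=K^2\Big(\frac{m_r^2}2-2m_r+4\log\Big(1+\frac{m_r}2\Big)\Big)=(1+o(1))\frac{\log r}{r^2}.\]
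The two losses in (\ref{eq:rho}) are $o(r^{-2})$. Indeed, Lemma~\ref{lemma:functions}(i) gives $(r-1)|\varphi(-\theta)|\leq K^4m_r^3/2$, and $\beta,\gamma\in[0,h]$ gives $\frac K2(\beta-\gamma)^2\leq K^3m_r^2/2$. Since $\log\frac r{r-1}=\frac1r+O(r^{-2})$, we conclude that
\[\rho=\frac1r+(1+o(1))\frac{\log r}{r^2}.\]
Finally, take $x=3D/4=3K/2$. Then $\varphi(-x)=O(K^2)$, so $x+\varphi(-x)=(3/2+o(1))K$. This exceeds both $\rho=(1+o(1))K$ and $\theta+K/2=(1/2+o(1))K$. Thus (\ref{eq:conditions}) holds for every large $r$, and Lemma~\ref{lemma:union} gives the last bound.
\end{proof}

\end{document}
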